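\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\prim}{\mathrm{prim}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\PSL}{PSL}

\begin{document}

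\title{Phantoms and the Categorical LG/Fano Correspondence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The LG/Fano correspondence splits the state space of a Fano hypersurface into a Landau-Ginzburg sector and a set of massive vacua. Orlov's theorem lifts the splitting to the derived category. There one may ask whether it can be refined. Cohomology cannot decide this, because a component may be a phantom, with no state space at all. We settle two cases. First, the Landau-Ginzburg sector (the Kuznetsov component) of every smooth cubic fivefold is semiorthogonally indecomposable. Second, the threefold $\PP(1,1,1,3)$, all of whose vacua are massive, has no phantoms. In particular, every exceptional collection of length six on it is full. Both proofs attach to a component an autoequivalence of a K3 category. The key point in the second proof is that the autoequivalences of a general double plane, modulo shifts and the covering involution, act faithfully on the twisted sector of that involution.
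\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the uniqueness of the collapsing phenomenon in the LG/Fano correspondence. Let $W$ be a non-degenerate quasi-homogeneous polynomial of degree $d$ and weights $w_1,\dots,w_N$. Suppose that the hypersurface $\mathcal X_W=\{W=0\}$ has index $r=\sum_jw_j-d>0$. Acosta \cite{Acosta} showed that the state space of $\mathcal X_W$ is the sum of the FJRW state space of $W$ and $r$ further lines, the massive vacua. The categorical counterpart is Orlov's semiorthogonal decomposition \cite{Orlov}
\begin{equation}\label{orlov}
D^b(\mathcal X_W)=\langle \MF(W),\cO,\dots,\cO(r-1)\rangle .
\end{equation}
Here $\MF(W)$ is the category of graded matrix factorizations, also called the Kuznetsov component of $\mathcal X_W$.

Two questions arise. Can anything more be split off from the Landau-Ginzburg sector $\MF(W)$? And can the massive vacua hide a sector that carries no states? Such a sector is a \textit{phantom}: a non-zero admissible subcategory with vanishing Hochschild homology. Phantoms exist on smooth projective varieties \cite{BGKS,GO}, even on rational surfaces with full exceptional collections \cite{Krah}. So neither question can be answered by comparing state spaces.

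Pirozhkov \cite{Pirozhkov} proved that $\PP^2$ has no phantoms. He restricted a subcategory to an anticanonical curve, and used a result of Addington \cite{Add} to obtain an autoequivalence of that curve. We take this strategy from him. Nordskova and Van den Bergh \cite{NVdB} have used anticanonical K3 surfaces in a similar way to study full exceptional collections on Fano threefolds. For phantoms, the passage from curves to K3 surfaces meets an obstacle. A phantom gives an autoequivalence which is trivial on cohomology, and on a K3 surface there is an enormous supply of these \cite{BB}. We overcome this in two situations. We do not settle either question in general, and in particular we prove nothing about $\PP^3$ or the quartic threefold. Section \ref{examples} shows where the method stops.

\subsection{Statement of Results}
We work over $\C$.

\medskip
\noindent\textbf{The Landau-Ginzburg sector.}
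For a cubic fourfold, $\MF(W)$ is a connected Calabi-Yau category and is therefore indecomposable. For a cubic fivefold it is only fractional Calabi-Yau, of dimension $7/3$, and that argument is unavailable.

\begin{theo}[Indecomposability]\label{fivefold}
Let $X=\{W=0\}\subset\PP^6$ be any smooth cubic fivefold. The only admissible subcategories of $\MF(W)$ are $0$ and $\MF(W)$. In particular, $\MF(W)$ contains no exceptional objects and no phantoms, and the decomposition $(\ref{orlov})$ cannot be refined.
\end{theo}

\noindent\textbf{The massive sector.}
A weighted projective space is the extreme case of (\ref{orlov}) in which the Landau-Ginzburg sector is empty. The stack $\PP(1,1,1,3)$ has six massive vacua. By \cite{BKR} it is derived equivalent to its crepant resolution, the smooth toric threefold $\PP_{\PP^2}(\cO\oplus\cO(3))$.

\begin{theo}[Absence of phantoms]\label{phantom}
The derived category of $\PP(1,1,1,3)$, equivalently that of $\PP_{\PP^2}(\cO\oplus\cO(3))$, contains no phantom.
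\end{theo}

We know of no earlier threefold with a full exceptional collection for which phantoms have been excluded.

\begin{cor}\label{full}
Every semiorthogonal decomposition of this category has at most six non-zero components, and every exceptional collection of length six in it is full.
\end{cor}

Theorem \ref{phantom} rests on the following result. Let $S\to\PP^2$ be a double cover branched along a smooth sextic, with covering involution $\iota$. The twisted sector of the orbifold $[S/\iota]$ is the ramification curve. Its even cohomology has dimension two.

\begin{theo}[Faithfulness of the twisted sector]\label{faithful}
Suppose that $S$ has Picard rank one. The projective action on the twisted sector defines a homomorphism
\[
\rho:\Aut D^b(S)\longrightarrow \PSL_2(\Q).
\]
Its image is $\Gamma_1(3)$, and its kernel is generated by $[1]$ and $\iota^*$.
\end{theo}

Thus the autoequivalences which are invisible in the cohomology of $S$ become visible in orbifold cohomology, apart from the even shifts.

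\subsection{Plan of the paper}
Section \ref{twists} attaches an autoequivalence to an admissible subcategory. Section \ref{lg} proves Theorem \ref{fivefold}. Section \ref{massive} proves Theorems \ref{faithful} and \ref{phantom} and Corollary \ref{full}, and ends with examples.

\section{Twists Along an Anticanonical Divisor}\label{twists}

\subsection{The set-up}
All categories are smooth and proper dg categories. Functors are given by kernels, and natural transformations are morphisms of kernels. We write $\mathsf S_{\cD}$ for the Serre functor of $\cD$ and $N(\cD)$ for its numerical Grothendieck group. The latter is additive for semiorthogonal decompositions.

Let $F:\cD\to\cC$ be a functor with right adjoint $F^R$. Its \textit{twist} is the cone of $FF^R\to\id$. Its \textit{cotwist} is the cone of $\id\to F^RF$. If $F$ is spherical, both are autoequivalences.

We use the following result of Addington \cite[Section 2]{Add}: \textit{if $F$ is spherical and its cotwist is a shift of $\mathsf S_{\cD}$, then the restriction of $F$ to any admissible subcategory of $\cD$ is spherical.} The hypothesis holds for restriction to an anticanonical divisor.

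\subsection{The twist of a subcategory}

\begin{lemma}\label{twistlemma}
Let $R:\cD\to\cC$ be spherical, with cotwist a shift of $\mathsf S_{\cD}$. Let $T$ be its twist and $\kappa:\id\to T$ the natural map. For an admissible subcategory $\cB\subset\cD$, put $F=R|_{\cB}$ and form the triangle
\[
FF^R\longrightarrow\id\xrightarrow{\ \varepsilon\ }T_{\cB}.
\]
Then:
\begin{enumerate}
\item $T_{\cB}$ is an autoequivalence of $\cC$;
\item $\kappa=\varepsilon'\circ\varepsilon$ for some $\varepsilon':T_{\cB}\to T$;
\item if $\varepsilon$ is an isomorphism, then $R(\cB)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is Addington's result. Let $i$ be the inclusion of $\cB$. The counit of $F$ is the composite $R\,ii^RR^R\to RR^R\to\id$. Hence $\kappa$ vanishes on $FF^R$, which gives (2). If $\varepsilon$ is invertible, then $FF^R=0$. Since $F$ is a retract of $FF^RF$, we get $F=0$.
\end{proof}

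\section{The Landau-Ginzburg Sector of a Cubic Fivefold}\label{lg}

\subsection{The set-up}
Let $W(x_0,\dots,x_6)$ define a smooth cubic $X$, and put $\cA=\MF(W)$. Denote the shift of grading on matrix factorizations by $\tau$. Then
\[
\tau^3\cong[2],\qquad \mathsf S_{\cA}\cong\tau^{-7}[7]\cong\tau^{-1}[3].
\]
The even cohomology of $X$ is spanned by the six powers of the hyperplane class. It follows from (\ref{orlov}), with $r=4$, that
\begin{equation}\label{rank}
\operatorname{rank}N(\cA)=2,\qquad \HH_{\pm2}(\cA)=0.
\end{equation}

Given a hyperplane $H$, choose coordinates with $H=\{x_0=0\}$ and put
\[
W_0=W|_H,\qquad g=(\partial W/\partial x_0)|_H,\qquad Y=X\cap H.
\]

\begin{lemma}\label{hyperplane}
For very general $H$, the cubic fourfold $Y$ is smooth, $H^4_{\prim}(Y,\Q)$ contains no non-zero Hodge class, and $g\neq0$ in the Jacobian ring $\Jac(W_0)$.
\end{lemma}

\begin{proof}
The primitive cohomology of $Y$ is its vanishing cohomology, and it contains $H^{3,1}(Y)\neq0$. The second assertion is therefore the Noether-Lefschetz theorem \cite[Chapter 3]{Voisin}.

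If $g=0$ in $\Jac(W_0)$, then some polar quadric $\{\partial_vW=0\}$ with $v\neq0$ contains $H$. The polar quadrics form a base point free system, so the general one is smooth. The reducible ones thus form a family of dimension at most five. Each contains at most two hyperplanes, whereas the hyperplanes form a family of dimension six.
\end{proof}

Fix such an $H$ and put $\cC=\MF(W_0)$. Restriction $R:\cA\to\cC$ has the push-forward as its right adjoint. The Koszul resolution of $\cO_H$ gives a triangle
\begin{equation}\label{unit}
\tau^{-1}\xrightarrow{\ x_0\ }\id\longrightarrow R^RR .
\end{equation}
Write $W=W_0+x_0\widetilde g$. The push-forward of a factorization $E$ of $W_0$ is the tensor product of $E[x_0]$ with the factorization $(x_0,\widetilde g)$. Setting $x_0=0$ gives a second triangle, functorially in $E$:
\begin{equation}\label{counit}
RR^R\longrightarrow\id\xrightarrow{\ \pm g\ }\tau^2 .
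\end{equation}
Thus $R$ is spherical, with cotwist $\tau^{-1}[1]\cong\mathsf S_{\cA}[-2]$, twist $\tau^2$, and $\kappa=\pm g$.

A power of $x_0$ lies in the Jacobian ideal of $W$, so $x_0$ acts nilpotently on $\cA$. By (\ref{unit}), $R(E)=0$ therefore implies $E=0$.

The natural transformations of $\cC$ are computed in \cite[Theorem 1.2]{BFK}. The odd Hochschild cohomology vanishes, and
\begin{equation}\label{jac}
\Hom(\id_{\cC},\tau^j)=\Jac(W_0)_j\qquad\text{for }j\neq3.
\end{equation}
(The two narrow sectors contribute only when $j=3$.) In particular, this space is $0$ for $j<0$ and $\C$ for $j=0$. By Lemma \ref{hyperplane}, $\kappa\neq0$.

\subsection{Autoequivalences of the K3 category}
We regard $\cC$ as a subcategory of $D^b(Y)$. Let $M$ be the variety of lines on $Y$. We recall the following facts, which hold because $Y$ has no primitive Hodge classes.

\begin{enumerate}
\item[(a)] \cite{AT,Huy} Autoequivalences of $\cC$ act by Hodge isometries on its Mukai lattice, which is unimodular. With the form $-\chi$, the sublattice $N(\cC)$ is the root lattice $A_2$. Its orthogonal complement is $H^4_{\prim}(Y,\Z)$, up to the sign of the form. The functor $\tau$ acts on $A_2$ by a rotation of order three, and trivially on $H^4_{\prim}$.

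\item[(b)] \cite[Appendix A]{BLMS}, \cite{LPZ} There is a stability condition on $\cC$ for which every object $E$ with $\dim\Ext^1(E,E)=4$ is stable. The universal line gives a family $\mathcal E=\{E_\ell\}_{\ell\in M}$ of such objects, whose class is a root $\lambda\in A_2$. This family makes $M$ the fine moduli space of stable objects of class $\lambda$ and of a fixed phase.

\item[(c)] \cite[Section 5]{Add} The functor $U=R\Hom(\mathcal E,-):\cC\to D^b(M)$ is spherical with cotwist $[-2]$. Since $\HH^3(\cC)=0$, this gives $U^RU\cong\id\oplus[-2]$.

\item[(d)] \cite{BD} The functor $U$ induces an isomorphism $H^4_{\prim}(Y,\Z)\cong H^2_{\prim}(M,\Z)$. Hence $\operatorname{Pic}M$ is generated by the Pl\"ucker class $h$. The sublattice $\Z h\oplus H^2_{\prim}(M,\Z)$ has index three in $H^2(M,\Z)$.

\item[(e)] \cite{Beauville,HT} An automorphism of $M$ acting trivially on $H^2(M,\Z)$ is the identity.
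\end{enumerate}

For a very general cubic fourfold, the next statement is due to Huybrechts \cite[Theorem 1.2]{Huy}. The hyperplane sections of a fixed $X$ form only a six-dimensional family, so we give a proof under our Hodge-theoretic hypothesis.

\begin{prop}\label{aut}
If an autoequivalence $\Phi$ of $\cC$ acts as the identity on $H^4_{\prim}(Y)$, then $\Phi\cong\tau^j$ for some $j\in\Z$.
\end{prop}

\begin{proof}
The six roots of $A_2$ are the classes $\pm\tau^a\lambda$. By (b), the objects $\Phi(E_\ell)$ are stable, and their phase is constant because $M$ is connected. So we can choose integers $a,b$ such that $\Psi=\tau^a\Phi[b]$ preserves the class and the phase of the $E_\ell$.

By (b) again, there are an automorphism $f$ of $M$ and a line bundle $\mathcal L$ on $M$ with
\begin{equation}\label{family}
U\circ\Psi^{-1}\cong\mathcal L\otimes f^*U .
\end{equation}
We show that $f$ and $\mathcal L$ are trivial.

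The functor $\Psi$ acts on $H^4_{\prim}(Y)$ by $(-1)^b$. Apply (\ref{family}) to a primitive class and take the component in $H^2(M)$. The component in $H^0(M)$ vanishes, so $\mathcal L$ does not contribute. We find that $f^*=(-1)^b$ on $H^2_{\prim}(M)$. Also $f^*h=h$. An isometry of $H^2(M,\Z)$ cannot act by opposite signs on the two summands of a sublattice of index three. Hence $b$ is even, and $f=\id$ by (e).

Now $\Psi$ acts trivially on $A_2^\perp$, hence on the discriminant group of $A_2$. So it acts on $A_2$ by an element of the Weyl group. This element fixes the root $\lambda$, so it is the identity. Apply (\ref{family}) to an object of class $\lambda$. The class $U(\lambda)$ has rank $\chi(\lambda,\lambda)=-2$, and it is numerically unchanged by $\mathcal L\otimes-$. Thus $\mathcal L$ is numerically trivial, and therefore trivial.

Composing (\ref{family}) with $U^R$ and using (c), we obtain
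\[
\Psi^{-1}\oplus\Psi^{-1}[-2]\cong\id\oplus[-2].
\]
The kernel of an autoequivalence of $\cC$ has only scalar endomorphisms. By the Krull-Schmidt theorem in $D^b(Y\times Y)$, we get $\Psi\cong\id$. Since $b$ is even and $[2]\cong\tau^3$, the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{fivefold}}
Let $\cB\subset\cA$ be a non-zero admissible subcategory. Let $F$, $T_{\cB}$ and $\varepsilon$ be as in Lemma \ref{twistlemma}.

\textit{Step 1.} The functor $FF^R$ factors through $\cA$. By (\ref{rank}) it annihilates $H^{3,1}(Y)$. Its action on cohomology is a morphism of rational Hodge structures, and $H^4_{\prim}(Y,\Q)$ is the smallest Hodge substructure containing $H^{3,1}(Y)$. So $FF^R$ annihilates all primitive classes, and $T_{\cB}$ fixes them. By Proposition \ref{aut}, $T_{\cB}\cong\tau^j$ for some $j$.

\textit{Step 2.} By Lemma \ref{twistlemma}(2), the non-zero transformation $\kappa$ factors as
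\[
\id\xrightarrow{\ \varepsilon\ }\tau^j\xrightarrow{\ \varepsilon'\ }\tau^2 .
\]
By (\ref{jac}), $0\leq j\leq2$. If $j=0$, then $\varepsilon$ is a non-zero scalar. Then $R(\cB)=0$ by Lemma \ref{twistlemma}(3), and so $\cB=0$. Therefore $j=1$ or $j=2$.

\textit{Step 3.} By (a), the endomorphism $1-\tau^j$ of $N(\cC)$ has rank two. It is induced by $FF^R$, so it factors through $N(\cB)$. Hence every non-zero admissible subcategory of $\cA$ has numerical rank at least two. By (\ref{rank}), $\cB$ and $\cB^\perp$ cannot both be non-zero. Thus $\cB=\cA$. \hfill$\square$

\section{The Massive Sector of $\PP(1,1,1,3)$}\label{massive}

\subsection{The set-up}
Let $X=\PP_{\PP^2}(\cO\oplus\cO(3))$. It is the union of the total space of $\cO(3)$, with fiber coordinate $y$, and a section at infinity. Choose a very general sextic $f(x_1,x_2,x_3)$. Then
\[
S=\{y^2=f\}\overset{j}{\hookrightarrow}X
\]
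is a K3 surface of Picard rank one. It is an anticanonical divisor of $X$, with normal bundle $\cO_S(6)$.

The group $\C^*$ acts on $X$ by scaling $y$. Its subgroup $G=\{1,\iota\}$ of order two preserves $S$. The fixed locus of $\iota$ on $S$ is the sextic curve $C=\{y=f=0\}$.

Let $\mathsf T$ be the twist along the spherical object $\cO_S$, and let $\mathsf L=\cO_S(1)\otimes-$. Both commute with $\iota^*$.

\subsection{Generators and a relation}
We use the following results of Bridgeland \cite[Theorems 1.1 and 12.1, Section 13]{Bridgeland} and Bayer-Bridgeland \cite[Theorems 1.3, 1.4 and 4.1]{BB}.

The distinguished component $\Stab^\dagger(S)$ of the space of stability conditions is preserved by all autoequivalences. Let $\mathfrak D$ be its quotient by $\widetilde{\mathrm{GL}}{}_2^+(\mathbb R)$. Let $\Aut^0$ be the group of autoequivalences acting trivially on $H^*(S,\Z)$. Normalize the central charge to be $\exp(zH)$, with $H=c_1(\cO_S(1))$. This gives a connected Galois covering
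\[
\mathfrak D\longrightarrow\mathfrak h^0
\]
with group $\Aut^0/\langle[2]\rangle$. Here $\mathfrak h^0$ is the upper half plane with the points orthogonal to $(-2)$-classes removed. The group $\Aut^0/\langle[2]\rangle$ is free on the squares of the twists along spherical vector bundles. A small loop around the point $z=i$, reached vertically from large volume, has monodromy $\mathsf T^{\pm2}$.

\begin{lemma}\label{generators}
The group $\Aut D^b(S)$ is generated by $\mathsf T$, $\mathsf L$, $[1]$ and $\iota^*$. Moreover, $(\mathsf T\mathsf L)^3\cong\iota^*[1]$.
\end{lemma}

\begin{proof}
This is a standard consequence of the results just quoted, and we recall the argument.

Since $H^2=2$, the orientation preserving isometries of $N(S)$ form the group $\{\pm1\}\times\PSL_2(\Z)$. The functors $\mathsf L$ and $\mathsf T$ act by $z\mapsto z+1$ and $z\mapsto-1/z$. The $(-2)$-classes correspond to binary quadratic forms of discriminant $-4$, so the removed points form the orbit of $i$.

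The only Hodge isometries of the transcendental lattice are $\pm1$. The involution $\iota^*$ acts by $-1$ on that lattice and trivially on $N(S)$. It fixes the stability conditions at large volume, so it acts trivially on $\mathfrak D$. It follows that
\[
\Gamma=\Aut D^b(S)/\langle[1],\iota^*\rangle
\]
is the Galois group of the connected orbifold covering $\mathfrak D\to[\mathfrak h^0/\PSL_2(\Z)]$.

The fundamental group of the base is generated by the loop around the cusp and the half turn around $i$. The first maps to $\mathsf L^{\pm1}$. The second maps to an element $\gamma\in\Gamma$ which satisfies $\gamma^2=\mathsf T^{\pm2}$ and has the same image as $\mathsf T$ in $\PSL_2(\Z)$. Then $\gamma^{-1}\mathsf T$ lies in the free group $\Aut^0/\langle[2]\rangle$ and commutes with the free generator $\mathsf T^2$. So it is a power of $\mathsf T^2$, and $\gamma$ is a power of $\mathsf T$. This proves the first assertion.

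Let $\pi:S\to\PP^2$ be the double cover. The functor $\pi^*$ is spherical. Its cotwist is $\cO(-3)\otimes-$, which is a shift of the Serre functor, and its twist is $\iota^*\mathsf L^{-3}[1]$. By \cite[Theorem 4.14]{HLS}, the twist factors along $D^b(\PP^2)=\langle\cO,\cO(1),\cO(2)\rangle$ as
\[
\mathsf T\circ(\mathsf L\mathsf T\mathsf L^{-1})\circ(\mathsf L^2\mathsf T\mathsf L^{-2})=(\mathsf T\mathsf L)^3\,\mathsf L^{-3}.
\]
This gives the relation.
\end{proof}

\subsection{The twisted sector}
On the equivariant Grothendieck group $K_0^G(S)$, consider the form
\[
\chi_\iota(A,B)=\sum_k(-1)^k\operatorname{tr}\bigl(\iota\mid\Ext^k(A,B)\bigr).
\]
Split the derived restriction of $A$ to $C$ into eigenspaces $A_+\oplus A_-$, and put
\[
r(A)=\operatorname{rank}A_+-\operatorname{rank}A_-,\qquad e(A)=\tfrac12(\deg A_+-\deg A_-).
\]
The normal bundle of $C$ in $S$ is $K_C$, and $\iota$ acts on it by $-1$. We have
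\[
\frac{\operatorname{td}(C)}{1+\exp(-K_C)}=\Bigl(1-\frac{K_C}2\Bigr)\cdot\frac12\Bigl(1+\frac{K_C}2\Bigr)=\frac12 .
\]
The holomorphic Lefschetz formula therefore gives
\begin{equation}\label{lefschetz}
\chi_\iota(A,B)=r(A)e(B)-e(A)r(B).
\end{equation}
The line bundle $\cO_S(k)$ has $(r,e)=(1,3k)$. Thus $(r,e)$ identifies the quotient of $K_0^G(S)\otimes\Q$ by the radical of $\chi_\iota$ with the symplectic plane $\Q^2$. We call this plane the \textit{twisted sector}.

\subsection{Proof of Theorem \ref{faithful}}
The kernels of the four generators in Lemma \ref{generators} can be linearized for the diagonal action of $G$ on $S\times S$. Hence so can the kernel of every autoequivalence. Such a kernel is simple, so its linearization is unique up to the sign character \cite{Ploog}.

A linearized autoequivalence acts on $K_0^G(S)$ and preserves $\chi_\iota$. So it acts on the twisted sector. Changing the linearization changes this action by a sign. This defines the homomorphism $\rho$, and clearly $\rho([1])=\rho(\iota^*)=1$.

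The twist $\mathsf T$ sends $B$ to the cone of $R\Hom(\cO_S,B)\otimes\cO_S\to B$. By (\ref{lefschetz}), in the coordinates $(r,e)$ we have
\[
\rho(\mathsf T)=\begin{pmatrix}1&-1\\0&1\end{pmatrix},\qquad
\rho(\mathsf L)=\begin{pmatrix}1&0\\3&1\end{pmatrix}.
\]
These are the standard generators $a,b$ of the congruence group $\Gamma_1(3)$. This group does not contain $-1$, and it has the presentation $\langle a,b\mid(ab)^3=1\rangle$. (It is the triangle group of type $(3,\infty,\infty)$.)

By Lemma \ref{generators}, the assignment $a\mapsto\mathsf T$, $b\mapsto\mathsf L$ defines a surjection $\Gamma_1(3)\to\Gamma$. Its composite with $\rho$ is the inclusion of $\Gamma_1(3)$ in $\PSL_2(\Q)$. Hence $\rho$ maps $\Gamma$ isomorphically onto $\Gamma_1(3)$. \hfill$\square$

\subsection{Proof of Theorem \ref{phantom}}
Let $\cB\subset D^b(X)$ be admissible with $\HH_*(\cB)=0$. The variety $X$ has a full exceptional collection of six line bundles. So $K_0(\cB)$ is a direct summand of $\Z^6$ whose rank is $\dim\HH_0(\cB)$. Hence $K_0(\cB)=0$.

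Let $P\in D^b(X\times X)$ be the kernel of the right projection onto $\cB$, with its counit $P\to\cO_\Delta$. This morphism is part of the decomposition triangle of $\cO_\Delta$ for the induced semiorthogonal decomposition of $D^b(X\times X)$ \cite{Kuznetsov}. It is therefore unique up to a unique isomorphism.

We apply Lemma \ref{twistlemma} to $R=j^*$. The kernel of $FF^R$ is then $P|_{S\times S}$.

\textit{Step 1: $\cB$ is invariant under $\iota$.} This is an instance of the rigidity of semiorthogonal decompositions \cite{KO}. Choose generators $B$ of $\cB$ and $A$ of $\cB^\perp$. For $t\in\C^*$, we have $t^*\cB\subset\cB$ if and only if $\Ext^*(t^*B,A)=0$. By semicontinuity, such $t$ form a Zariski open submonoid of $\C^*$, which must be all of $\C^*$.

By uniqueness, $P$ acquires a $G$-linearization for which the counit is equivariant. This linearizes $T_{\cB}$ as well.

\textit{Step 2: $P$ acts as zero on $K_0^G(X)$.} By the projective bundle formula, $K_0^G(X)$ is free of rank six over the representation ring $\Z[s]/(s^2-1)$. Setting $s=1$ recovers $K_0(X)$.

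The kernel $P$ acts by an idempotent matrix $A_0+sA_1$, where $A_0$ and $A_1$ have integer entries. Since $K_0(\cB)=0$, we have $A_0+A_1=0$. Setting $s=-1$, we see that $2A_0$ is idempotent. It is then divisible by every power of $2$. Hence $A_0=A_1=0$.

\textit{Step 3: $T_{\cB}$ is an even shift.} The functor $FF^R$ is the composite of $j_*$, the projection, and $j^*$. By Step 2 it acts as zero on $K_0^G(S)$. Hence $\rho(T_{\cB})=1$. By Theorem \ref{faithful}, $T_{\cB}$ lies in the group generated by $[1]$ and $\iota^*$.

The class of $P$ in $K_0(X\times X)\cong\operatorname{End}K_0(X)$ is zero, so $T_{\cB}$ also acts trivially on $H^*(S,\Z)$. It follows that $T_{\cB}\cong[2k]$ for some integer $k$.

\textit{Step 4: $j^*\cB=0$.} The twist of $j^*$ is $\cO_S(-6)\otimes-[2]$. By \cite{HuyT}, the transformation $\kappa$ is the product of the universal Atiyah class with the class in $H^1(S,T_S(-6))$ of the normal bundle sequence of $S$ in $X$. The latter class is non-zero, because the isomorphism type of $S$ varies to first order with $f$. By the Hochschild-Kostant-Rosenberg isomorphism, $\kappa\neq0$.

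By Lemma \ref{twistlemma}(2), $\kappa$ factors as
\[
\cO_\Delta\xrightarrow{\ \varepsilon\ }\cO_\Delta[2k]\xrightarrow{\ \varepsilon'\ }\cO_\Delta(-6)[2],
\]
where $\Delta$ is now the diagonal of $S$. Both maps are non-zero. The first forces $k\geq0$ and the second forces $k\leq1$. If $k=1$, then $\varepsilon'$ would be a non-zero section of $\cO_S(-6)$, which is impossible. So $k=0$ and $\varepsilon$ is a non-zero scalar. Lemma \ref{twistlemma}(3) gives $j^*\cB=0$.

\textit{Step 5: $\cB=0$.} By Step 4, every $B\in\cB$ is supported on $X\setminus S$, where $\omega_X$ is trivial. So $B\otimes\omega_X\cong B$. Serre duality then shows that $\cB$ and $\cB^\perp$ are orthogonal in both directions. Since $X$ is connected, one of them is zero. As $K_0(\cB)=0$, it is $\cB$. \hfill$\square$

\begin{proof}[Proof of Corollary \ref{full}]
By Theorem \ref{phantom}, every non-zero component contributes at least one to the rank of $K_0(X)=\Z^6$. The orthogonal of an exceptional collection of length six has rank zero, so it vanishes.
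\end{proof}

\subsection{Examples}\label{examples}

\subsubsection{The square of a spherical twist}
For $\cB=\langle\cO_X\rangle$ we have $T_{\cB}=\mathsf T$. On $H^*(S,\Z)$ this is a reflection, so $\mathsf T^2$ acts trivially there. On the twisted sector it is a transvection, and
\[
\rho(\mathsf T^2)=\begin{pmatrix}1&-2\\0&1\end{pmatrix}.
\]
The difference comes from the sign by which $\iota$ acts on $H^2(S,\cO_S)$. That sign makes the form (\ref{lefschetz}) antisymmetric.

\subsubsection{The limits of the method}
For $\PP^3$ one can take a quartic surface invariant under a reflection. The fixed curve is a plane quartic, and the same computation gives
\[
\rho(\mathsf T)=\begin{pmatrix}1&-1\\0&1\end{pmatrix},\qquad
\rho(\mathsf L)=\begin{pmatrix}1&0\\2&1\end{pmatrix}.
\]
Their product has order two in $\PSL_2(\Q)$, whereas $\mathsf T\mathsf L$ has order four modulo shifts. So the twisted sector is no longer faithful, and Step 3 fails.

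For a quartic threefold, the hyperplane sections are K3 surfaces. These have spherical objects, so the analogue of Proposition \ref{aut} is false for them.

\end{document}
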